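\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\MM}{\mathsf M}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{The Triangular Hilbert Transform Along the Primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $1<p_1,p_2<\infty$ and $\frac1r=\frac1{p_1}+\frac1{p_2}$. We show that the triangular Hilbert transform along the primes,
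\[
\cT_{\mathbb P}(f,g)(x,y):=\sum_{n\ne0}\frac{\Lambda(|n|)}{n}f(x+n,y)g(x,y+n),
\]
maps $\ell^{p_1}(\Z^2)\times\ell^{p_2}(\Z^2)$ to $\ell^r(\Z^2)$ if and only if $r>1$. For $p_1,p_2>2$ we also bound the maximal function and the variation of its truncations. Consequently the bilinear ergodic Hilbert transform along the primes converges almost everywhere for any two commuting transformations. The theorem contains Carleson's theorem along the primes and, for $r>1$, the bounds for the bilinear Hilbert transform along the primes. The main new estimate says that, for most primes $p$, the triangular Hilbert transform changes little when its kernel is restricted to the multiples of $p$. We derive it from a box norm inequality which is uniform in the number of scales.
\end{abstract}
\maketitle

\section{Introduction}

Two modulation invariant singular integrals were recently bounded along the primes: the Carleson operator, by Fragkos, Krause, Miheisi and Sun \cite{FKMS}, and the bilinear Hilbert transform, by these authors and Lacey \cite{FKLMS}. With $\Lambda$ the von Mangoldt function, they are
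\[
\mathcal C_{\mathbb P}f(x):=\sup_\theta\Big|\sum_{n\ne0}\frac{\Lambda(|n|)}{n}f(x-n)e^{2\pi in\theta}\Big|,\qquad
\mathcal H_{\mathbb P}(f,g)(x):=\sum_{n\ne0}\frac{\Lambda(|n|)}{n}f(x-n)g(x+n).
\]
Both are specializations of one operator on $\Z^2$, the triangular Hilbert transform along the primes, whose truncations are
\[
\cT_N(f,g)(x,y):=\sum_{1\le|n|\le N}\frac{\Lambda(|n|)}{n}f(x+n,y)g(x,y+n).
\]
We determine its range of boundedness. Below, $V^\rho$ is the $\rho$-variation in $N$.

\begin{theorem}\label{t:main}
Let $1<p_1,p_2<\infty$ and $\frac1r=\frac1{p_1}+\frac1{p_2}$.
\begin{enumerate}
\item[(i)] The estimate $\sup_N\|\cT_N(f,g)\|_{\ell^r}\le C\|f\|_{\ell^{p_1}}\|g\|_{\ell^{p_2}}$ holds if and only if $r>1$.
\item[(ii)] If $p_1,p_2>2$ and
\[
\rho>\rho(p_1,p_2):=\frac23\max\Big\{p_1,\ p_2,\ \frac{p_1}{p_1-2},\ \frac{p_2}{p_2-2}\Big\},
\]
then
\[
\big\|\sup_N|\cT_N(f,g)|\big\|_{\ell^r}\le\big\|V^\rho\big(\cT_N(f,g)\big)\big\|_{\ell^r}\le C\|f\|_{\ell^{p_1}}\|g\|_{\ell^{p_2}}.
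\]
When $p_1=p_2=3$, every $\rho>2$ is allowed.
\end{enumerate}
\end{theorem}

This gives a bilinear form of Cotlar's ergodic theorem along the primes, for two commuting transformations.

\begin{corollary}\label{c:ergodic}
Let $T,S$ be commuting invertible measure-preserving transformations of a $\sigma$-finite measure space $X$. Let $f\in L^{p_1}(X)$ and $g\in L^{p_2}(X)$, with exponents as in Theorem~\ref{t:main} and $r>1$. Then the series
\[
\sum_{p\text{ prime}}\frac{\log p}{p}\Big(f(T^px)g(S^px)-f(T^{-p}x)g(S^{-p}x)\Big)
\]
converges in $L^r(X)$. If $p_1,p_2>2$, it also converges almost everywhere. The same holds if the $j$th prime is given the weight $1/j$ in place of $(\log p)/p$.
\end{corollary}

Part (i) of Theorem~\ref{t:main} implies that $\mathcal C_{\mathbb P}$ is bounded on $\ell^{p_1}$ for all $1<p_1<\infty$, and that $\mathcal H_{\mathbb P}$ is bounded for $r>1$; see Section~\ref{s:final}. The paper \cite{FKLMS} also treats some exponents $r\le1$, for which the triangular operator is unbounded. It leaves open the maximal truncations of $\mathcal H_{\mathbb P}$ and the convergence of the associated ergodic series. For $p_1,p_2>2$ these are the case $S=T^{-1}$ of our results.

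The restriction $p_1,p_2>2$ comes only from the maximal theorem over the integers that we quote. Our proof carries an integer maximal estimate over to the primes on any open set of exponents with $r>1$.

\subsection{History}
Lacey and Thiele \cite{LT97,LT99} bounded the bilinear Hilbert transform, Lacey \cite{Lacey} its maximal truncations, and Demeter \cite{Demeter} proved the convergence of its ergodic counterpart. Along the primes, Cotlar's theorem for one function is due to Mirek and Trojan \cite{MT}. The Wiener--Wintner theorem \cite{F+} and double recurrence \cite{FK} were then established along the primes, and \cite{FKMS,FKLMS} followed. All of these results concern a single transformation.

The operator associated with two commuting flows is the triangular Hilbert transform
\begin{equation}\label{e:cont}
T_{a,b}(f,g)(x,y):=\int_{a<|t|<b}f(x+t,y)g(x,y+t)\,\frac{dt}{t},
\end{equation}
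see \cite{DT,KTZ}. For a long time only bounds growing with $b/a$ were known \cite{ZK,DKT}. Uniform bounds were obtained this year by OpenAI \cite{OAmax,OAvar} for $p_1=p_2=3$, and Li, Liu, Wang and Wu \cite{LLWW} extended the range.

\begin{theorem}\label{t:known}
Let $1<p_1,p_2<\infty$ and $\frac1r=\frac1{p_1}+\frac1{p_2}<1$. The following operators are bounded from $L^{p_1}(\R^2)\times L^{p_2}(\R^2)$ to $L^r(\R^2)$:
\begin{enumerate}
\item[(a)] $T_{a,b}$, uniformly in $0<a<b<\infty$ \cite[Theorem B]{LLWW};
\item[(b)] $\sup_{a<b}|T_{a,b}|$, if $p_1,p_2>2$ \cite[Theorem A]{LLWW};
\item[(c)] $\sup_{t_0<\dots<t_J}\big(\sum_j|T_{t_{j-1},t_j}|^\rho\big)^{1/\rho}$, if $p_1=p_2=3$ and $\rho>2$ \cite[Theorem 1.1]{OAvar}.
\end{enumerate}
\end{theorem}

Theorem~\ref{t:main} establishes all three statements along the primes.

\subsection{Proof Strategy}
We begin as in \cite{FKMS,FKLMS}. The $U^3$ estimates of \cite{F+} replace $\Lambda$ by a sum of weights $\Lambda_Q$, built from Ramanujan sums with denominators near $Q$. Theorem~\ref{t:known} bounds the contribution of $\Lambda_Q$ by $O(\log^2Q)$, and the problem is to obtain decay in $Q$.

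In \cite{FKLMS} the decay comes from Fourier analysis of a periodic form, combined with a vector-valued time-frequency theorem \cite{DPLMV}. Neither tool applies to the triangular operator. We obtain the decay from the following estimate instead.

\begin{theorem}\label{t:elliott}
Let $\cP$ be a set of $m$ primes with product $P$, let $\varepsilon_p\in[-1,1]$, and let $N_0\ge10P^2$. Then
\[
\Big\|\sup_N\Big|\sum_{p\in\cP}\varepsilon_p\sum_{N_0<|n|\le N}\frac{p\one_{p\mid n}-1}{n}f(x+n,y)g(x,y+n)\Big|\Big\|_{\ell^{3/2}}
\le Cm^{1-\frac1{2400}}\|f\|_{\ell^3}\|g\|_{\ell^3},
\]
with $C$ an absolute constant.
\end{theorem}

The triangle inequality gives $Cm$. Thus Theorem~\ref{t:elliott} is an analogue, for singular integrals, of Elliott's dual form of the Tur\'an--Kubilius inequality \cite[Chapter 4]{Elliott}. We apply it to the largest prime factor of each denominator.

Its proof has two parts. The analytic part, Theorem~\ref{t:box}, attaches a finite probability space to each vertex of the triangle. It shows that a bounded weight with small box norm on the product of these spaces gives a power saving, however many scales are present. To prove it we freeze one auxiliary variable and absorb the weight into the opposite edge of the triangle. That edge then has small Schatten norm, and the matrix energy method of \cite{OAmax,OAvar} can be made to detect this.

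The arithmetic part is needed because the weight in Theorem~\ref{t:elliott} is too large and too sparse for Theorem~\ref{t:box} when $m$ is small compared with the primes. We write it, up to a small error, as an average of images of one weight on a product of three biased cubes. This new weight does not depend on the sizes of the primes.

The paper is arranged as follows.
\begin{itemize}
\item Section~\ref{s:prelim} fixes notation and proves the single scale estimate.
\item Section~\ref{s:red} deduces the decay in $Q$ from Theorem~\ref{t:elliott}.
\item Section~\ref{s:per} deduces Theorem~\ref{t:elliott} from Theorem~\ref{t:box}.
\item Section~\ref{s:heat} proves Theorem~\ref{t:box}.
\item Section~\ref{s:final} interpolates, and derives the consequences.
\end{itemize}

\section{Preliminaries}\label{s:prelim}

\subsection{General Notation}
We write $A\lesssim B$ for $A\le CB$. The constants $C,c>0$ may depend on the exponents $p_1,p_2,\rho$, and on nothing else unless indicated. We call $(p_1,p_2)$ \emph{admissible} if $1<p_1,p_2<\infty$ and $\frac1r:=\frac1{p_1}+\frac1{p_2}<1$. A letter $p$ without subscript denotes a prime. The Hardy--Littlewood maximal operator on $\Z$ is $\MM$.

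The M\"obius, totient and divisor functions are $\mu,\phi,\tau$, and we set $\Lambda(-n):=\Lambda(n)$. The Ramanujan sums
\begin{equation}\label{e:ram}
c_q(n):=\sum_{\substack{a\bmod q\\(a,q)=1}}e^{2\pi ian/q}=\sum_{d\mid q}\mu(q/d)\,d\one_{d\mid n}
\end{equation}
are multiplicative in $q$, and $c_p(n)=p\one_{p\mid n}-1$.

We often use \emph{triangular coordinates}. Put $(x,y)=(-n_0,-n_1)$ and $n=n_0+n_1+n_2$. Then
\[
f(x+n,y)g(x,y+n)=G(n_1,n_2)H(n_2,n_0),
\]
where $G(n_1,n_2):=f(n_1+n_2,-n_1)$ and $H(n_2,n_0):=g(-n_0,n_0+n_2)$. These changes of variables preserve all Lebesgue norms, on $\Z^2$ and on $\R^2$.

\subsection{Norms of Weights}
For $1\le\rho\le\infty$, let $V^\rho(a_N)$ be the supremum of the $\ell^\rho$ norm of $(a_{N_j}-a_{N_{j-1}})_j$ over all finite increasing sequences of integers $N_j\ge0$. For $w:\Z\setminus\{0\}\to\mathbb C$, define $\cT^w_N$ like $\cT_N$, with $w$ in place of $\Lambda$. Since $\cT^w_0=0$, we have $\sup_N|\cT^w_N|\le V^\infty(\cT_N^w)\le2\sup_N|\cT^w_N|$.

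For admissible exponents, let $\|w\|_{p_1,p_2}$ and $\|w\|_{p_1,p_2;\rho}$ be the suprema of
\[
\sup_N\|\cT_N^w(f,g)\|_{\ell^r}\qquad\text{and}\qquad\|V^\rho(\cT^w_N(f,g))\|_{\ell^r},
\]
respectively, over finitely supported $f,g$ with $\|f\|_{\ell^{p_1}}=\|g\|_{\ell^{p_2}}=1$. We abbreviate
\[
\|w\|_*:=\|w\|_{3,3;\infty}.
\]
By the inequalities of Minkowski and H\"older,
\begin{equation}\label{e:trivial}
\|w\|_{p_1,p_2}\le\|w\|_{p_1,p_2;\rho}\le\sum_{n\ne0}\frac{|w(n)|}{|n|}.
\end{equation}

\begin{lemma}\label{l:norms}
Let $\|\cdot\|$ be any of these norms.
\begin{enumerate}
\item[(a)] $\|w\one_{|n|>N}\|\le2\|w\|$ for all $N$.
\item[(b)] $\|d\one_{d\mid n}w(n/d)\|\le\|w\|$ for all integers $d\ge1$.
\item[(c)] The norms are logarithmically convex in $(\frac1{p_1},\frac1{p_2})$, respectively $(\frac1{p_1},\frac1{p_2},\frac1\rho)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is immediate. For (b), apply the estimate for $w$ on each coset of $d\Z^2$ and sum by H\"older's inequality. For (c), fix the truncation points as functions of $(x,y)$. The increments then form a bilinear operator into $\ell^r(\ell^\rho)$, and complex interpolation applies.
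\end{proof}

\begin{lemma}\label{l:integers}
Let $\|\cdot\|$ be either $\|\cdot\|_{p_1,p_2}$ with admissible exponents, or $\|\cdot\|_{p_1,p_2;\rho}$ with $2<p_1,p_2<\infty$ and $\rho(p_1,p_2)<\rho\le\infty$. Then $\|c_q\one_{|n|>N}\|\lesssim\tau(q)$ for all $q$ and $N$.
\end{lemma}

\begin{proof}
By \eqref{e:ram} and Lemma~\ref{l:norms}, it suffices to prove $\|1\|<\infty$. In triangular coordinates, extend $G$ and $H$ to $\R^2$ so that they are constant on the square of side $1/5$ centered at each lattice point and vanish elsewhere. On the square centered at $(n_0,n_1)$, the operator $T_{1/2,N+1/2}$ of \eqref{e:cont} equals
\[
\sum_{1\le|n|\le N}\Big(\frac1{5n}+O(n^{-2})\Big)G(n_1,n_2)H(n_2,n_0).
\]
The error coefficients do not depend on $N$, so the $1$-variation of their contribution is bounded in $L^r$ by Minkowski's inequality. Hence each part of Theorem~\ref{t:known} implies its discrete version.

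It remains to interpolate parts (b) and (c). Choose $2/\rho<\theta<2/\rho(p_1,p_2)\le1$. Then $\theta<3/p_i$ and $\theta<3-6/p_i$ for $i=1,2$, so
\[
\Big(\frac1{p_1},\frac1{p_2},\frac1\rho\Big)=\theta\Big(\frac13,\frac13,\frac1{\theta\rho}\Big)+(1-\theta)(a_1,a_2,0)
\]
with $0<a_1,a_2<1/2$ and $\theta\rho>2$.
\end{proof}

\subsection{Box and Gowers Norms}
Let $\Omega_0,\Omega_1,\Omega_2$ be finite probability spaces. For a function $G$ on $\Omega_1\times\Omega_2$, let $\|G\|_{\cS^a}$ be the Schatten norm of the integral operator $L^2(\Omega_2)\to L^2(\Omega_1)$ with kernel $G$. This norm decreases in $a$, and $\|G\|_{\cS^2}=\|G\|_{L^2}$. The same notation is used for matrices.

The box norm of a function $W$ on $\Omega_0\times\Omega_1\times\Omega_2$ is given by
\[
\|W\|_\Box^8:=\EE\prod_{v\in\{0,1\}^3}\mathcal C^{v_0+v_1+v_2}W(\omega_0^{v_0},\omega_1^{v_1},\omega_2^{v_2}),
\]
where the six variables $\omega_i^0,\omega_i^1\in\Omega_i$ are independent and $\mathcal C$ is conjugation. It is a norm, and $\|W\|_\Box\le\|W\|_{L^8}$.

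Let $[N]:=\{1,\dots,N\}$. The norms $L^2[N]$ and $U^3[N]$ are normalized so that the constant $1$ has norm one. If a function $a$ on $[N]$ is extended by zero to $\Z/10N$, then $\|a\|_{U^3[N]}$ is comparable to the box norm of $a(n_0+n_1+n_2)$ on $(\Z/10N)^3$.

\subsection{Single Scale Estimates}
For $k\ge1$ let $I_k:=\{n:2^{k-1}<|n|\le2^k\}$.

\begin{lemma}\label{l:single}
Let $a$ be even, with $\|a\|_{L^2[2^k]}\lesssim k$ and $\|a\|_{U^3[2^k]}\lesssim\eta$, where $0<\eta\le1$. For admissible exponents and $\rho>1$,
\[
\|a\one_{I_k}\|_{p_1,p_2;\rho}\lesssim k\eta^c.
\]
\end{lemma}

\begin{proof}
On a product of probability spaces,
\[
|\EE\,W(\omega)F(\omega_0,\omega_1)G(\omega_1,\omega_2)H(\omega_2,\omega_0)|\le\|W\|_\Box\|F\|_{L^2}\|G\|_{L^4}\|H\|_{L^4}.
\]
To see this, remove $F$ by Cauchy--Schwarz, which doubles $\omega_2$. For fixed $\omega_2,\omega_2'$, bound the operator norm of $W(\cdot,\cdot,\omega_2)\overline{W(\cdot,\cdot,\omega_2')}$ by its $\cS^4$ norm. Then apply H\"older's inequality.

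Put $N=2^k$ and split each triangular coordinate into intervals of length $N$. For each pair of intervals, only $O(1)$ third intervals allow $n_0+n_1+n_2\in[N]$. Applying the last inequality in $\Z/10N$ to each such triple, and summing by H\"older's inequality, we obtain
\[
\Big\|\frac1N\sum_{n\in[N]}a(n)f(x+n,y)g(x,y+n)\Big\|_{\ell^2}\lesssim\|a\|_{U^3[N]}\|f\|_{\ell^4}\|g\|_{\ell^4}.
\]

Normalize $f,g$ in $\ell^4$. By symmetry it suffices to treat $n>0$. For an interval $I\subset(N/2,N]$, the Fourier transform of $N\one_I(n)/n$ has $L^1$ norm $O(k)$. Since modulation preserves the $U^3$ norm, the part of the operator with $n\in I$ has $\ell^2$ norm $O(k\eta)$.

Let $J=\lceil1/\eta\rceil$. If $J\le N/2$, divide $(N/2,N]$ into $J$ intervals of length $O(N/J)$. The maximum of the partial sums at their endpoints has $\ell^2$ norm $O(J^{1/2}k\eta)$. The maximum of the remaining incomplete sums has $\ell^2$ norm
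\[
\lesssim\Big(\sum_I\Big(\frac1N\sum_{n\in I}|a(n)|\Big)^2\Big)^{1/2}\lesssim J^{-1/2}k.
\]
If $J>N/2$, use singletons, so that there are no incomplete sums. In both cases $\|a\one_{I_k}\|_{4,4;\infty}\lesssim k\eta^{1/2}$. By \eqref{e:trivial}, all the other norms are $O(k)$, and Lemma~\ref{l:norms}(c) finishes the proof.
\end{proof}

\section{Reductions and Approach}\label{s:red}

We use the decomposition of \cite{F+,FKMS,FKLMS}. For $Q\in\{1,2,4,\dots\}$ and $k\ge1$ put
\[
\Lambda_Q:=\sum_{Q/2<q\le Q}\frac{\mu(q)}{\phi(q)}c_q,\qquad M_k:=\exp\big((\log2^k)^{1/10}\big),\qquad\mathcal E_k:=\Lambda-\sum_{Q\le M_k}\Lambda_Q.
\]
By \cite[Propositions 3.1 and 2.1]{F+}, for every $A\ge1$,
\begin{equation}\label{e:U3}
\|\mathcal E_k\|_{U^3[2^k]}\lesssim_Ak^{-A},\qquad\|\Lambda_Q\|_{U^3[N]}\lesssim Q^{-1/3}\quad(N\ge Q^{20}).
\end{equation}
The frequencies of $\Lambda_Q$ are $Q^{-2}$-separated. So for $Q\le M_k$ the large sieve gives
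\[
\|\Lambda_Q\|_{L^2[2^k]}^2\lesssim\sum_{Q/2<q\le Q}\frac1{\phi(q)}\lesssim1,
\]
and consequently $\|\mathcal E_k\|_{L^2[2^k]}\lesssim k$. Let $b_Q:=\min\{k\ge1:Q\le M_k\}$, so that $b_Q\lesssim(\log2Q)^{10}$. Then
\begin{equation}\label{e:decomp}
\Lambda=\sum_{k\ge1}\mathcal E_k\one_{I_k}+\sum_Qw_Q,\qquad w_Q:=\Lambda_Q\one_{|n|>2^{b_Q-1}}.
\end{equation}
By Lemma~\ref{l:single} and \eqref{e:U3}, for admissible exponents and $\rho>1$,
\begin{equation}\label{e:error}
\sum_{k\ge1}\|\mathcal E_k\one_{I_k}\|_{p_1,p_2;\rho}<\infty.
\end{equation}
The remaining terms will be summed using the next proposition.

\begin{proposition}\label{p:decay}
For every dyadic $Q$, we have $\|w_Q\|_*\lesssim\exp(-c\sqrt{\log Q})$.
\end{proposition}

\begin{proof}[Proof, assuming Theorem~\ref{t:elliott}]
By Lemma~\ref{l:integers} we may assume that $Q$ is large. Set
\[
Z:=\lceil\exp\sqrt{\log Q}\,\rceil,\qquad m:=\lceil Z^{1/2}\rceil.
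\]
Then $b_Q\le Z$, $2^{b_Q}\ge Q^{20}$ and $2^Z\ge10Q^{2m+1}$. By Lemma~\ref{l:single} and \eqref{e:U3}, the scales $I_k$ with $b_Q\le k\le Z$ contribute $O(Z^2Q^{-c})$. It remains to treat $\Lambda_Q\one_{|n|>2^Z}$.

First consider the $q$ with no prime factor above $Z$. By Lemma~\ref{l:integers} and Rankin's trick with exponent $1/\log Z$, they contribute
\[
\lesssim\sum_{\substack{q>Q/2\\p\mid q\Rightarrow p\le Z}}\frac{\mu(q)^2\tau(q)}{\phi(q)}\le\Big(\frac2Q\Big)^{1/\log Z}\prod_{p\le Z}\Big(1+\frac{2e}{p-1}\Big)\lesssim\exp(-c\sqrt{\log Q}).
\]

Write each remaining square-free $q$ as $q'p$, where $p>Z$ is its largest prime factor. For fixed $q'$, the prime $p$ runs over a set $\cP(q')\subset(y/2,y]$ of primes not dividing $q'$, where $y=Q/q'>Z$. By \eqref{e:ram}, the sum of the corresponding terms of $\Lambda_Q(n)$ is
\[
-\frac{\mu(q')}{\phi(q')}\sum_{d\mid q'}\mu(q'/d)\,d\one_{d\mid n}\sum_{p\in\cP(q')}\frac{c_p(n/d)}{p-1}.
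\]
Split $\cP(q')$ into at most $y/m$ sets of exactly $m$ primes and fewer than $m$ single primes. Each set has product $P\le Q^m$, so $2^Z/d\ge10P^2$. Also $1/(p-1)\le4/y$. Theorem~\ref{t:elliott} therefore gives
\[
\Big\|\one_{|n|>2^Z/d}\sum_{p\in\cP(q')}\frac{c_p}{p-1}\Big\|_*\lesssim\frac1y\Big(\frac ym\,m^{1-c}+m\Big)\lesssim Z^{-c}.
\]
Now apply Lemma~\ref{l:norms}(b) and sum over $d$ and $q'$. Since
\begin{equation}\label{e:divsum}
\sum_{q\le Q}\frac{\mu(q)^2\tau(q)}{\phi(q)}\le\prod_{p\le Q}\Big(1+\frac2{p-1}\Big)\lesssim\log^22Q,
\end{equation}
the total is $O(Z^{-c}\log^2Q)$.
\end{proof}

\section{Periodic Analysis}\label{s:per}

\subsection{A Box Norm Inequality}
For $i=0,1,2$, let $\Omega_i$ be a finite probability space without null points. Let $X_i:=\Z\times\Omega_i$ carry the product $\nu_i$ of counting measure and the probability measure. Points of $X_i$ are written $z_i=(x_i,\omega_i)$. Given arbitrary maps $\theta_i:\Omega_i\to[0,1)$, put
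\[
\xi_i(z_i):=x_i+\theta_i(\omega_i),\qquad\xi:=\xi_0(z_0)+\xi_1(z_1)+\xi_2(z_2).
\]
The following theorem is proved in Section~\ref{s:heat}.

\begin{theorem}\label{t:box}
Let $W:\Omega_0\times\Omega_1\times\Omega_2\to[-1,1]$ satisfy $\|W\|_\Box\le\delta$, where $0<\delta\le1$, and let $N_0\ge10/\delta$. For finitely supported $G,H$ and real $N\ge N_0$, set
\[
B_N(z_0,z_1):=\int_{X_2}\frac{\one_{N_0<|\xi|\le N}}{\xi}\,W(\omega_0,\omega_1,\omega_2)G(z_1,z_2)H(z_2,z_0)\,d\nu_2(z_2).
\]
Then, with an absolute implied constant,
\[
\big\|\sup_N|B_N|\big\|_{L^{3/2}(X_0\times X_1)}\lesssim\delta^{1/100}\|G\|_{L^3(X_1\times X_2)}\|H\|_{L^3(X_2\times X_0)}.
\]
\end{theorem}

It applies to periodic weights as follows.

\begin{lemma}\label{l:periodic}
Let $W$ and $\delta$ be as in Theorem~\ref{t:box}. Let $y_i:\Omega_i\to\Z/P$ be arbitrary maps, and put
\[
w(n):=P\,\EE_\omega W(\omega)\one_{n\equiv y_0(\omega_0)+y_1(\omega_1)+y_2(\omega_2)\bmod P}.
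\]
If $N_0\ge10P/\delta$, then $\|w\one_{|n|>N_0}\|_*\lesssim\delta^{1/100}$. Moreover, every $P$-periodic weight $w$ satisfies
\begin{equation}\label{e:L1}
\|w\one_{|n|>N_0}\|_*\lesssim\EE_{n\in\Z/P}|w(n)|\qquad(N_0\ge10P).
\end{equation}
\end{lemma}

\begin{proof}
After linearization and duality, we must bound $\sum_{n_0,n_1,n_2}w(n)\Phi(n_0,n_1,n_2)$, where $n=n_0+n_1+n_2$,
\[
\Phi(n_0,n_1,n_2):=\frac{\one_{N_0<|n|\le N(n_0,n_1)}}{n}F(n_0,n_1)G(n_1,n_2)H(n_2,n_0),
\]
and $F,G,H$ are finitely supported with $\ell^3$ norm one.

Let $a=(a_0,a_1,a_2)$ be uniformly distributed on the triples in $(\Z/P)^3$ with sum zero. Define $\theta_i$ by requiring that $P\theta_i(\omega_i)\in\{0,\dots,P-1\}$ represent $y_i(\omega_i)+a_i$. For fixed $\omega$, as $a$ and $(x_0,x_1,x_2)$ vary, $(P\xi_0,P\xi_1,P\xi_2)$ runs exactly once through the integer triples whose sum is congruent to $\sum_iy_i(\omega_i)$. Hence
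\[
\sum w\Phi=P^3\,\EE_a\iiint W(\omega)\Phi(P\xi_0,P\xi_1,P\xi_2)\,d\nu_0\,d\nu_1\,d\nu_2.
\]
Put $F^a(z_0,z_1):=F(P\xi_0,P\xi_1)$, and define $G^a,H^a$ in the same way. Since $n=P\xi$, Theorem~\ref{t:box} bounds the right side by a constant times
\[
P^2\delta^{1/100}\,\EE_a\|F^a\|_3\|G^a\|_3\|H^a\|_3.
\]
Any two of the $a_i$ are independent and uniform. So $\EE_a\|F^a\|_3^3=P^{-2}$, and likewise for $G^a$ and $H^a$. H\"older's inequality proves the first claim.

Taking one-point spaces and $W=\delta=1$ gives \eqref{e:L1} for $w=P\one_{n\equiv b}$. The general case follows from the triangle inequality.
\end{proof}

\subsection{Proof of Theorem~\ref{t:elliott}}
The construction below uses the intersection of three random sets. It is reminiscent of the disjointness problem in multiparty communication, a subject in which box norms go back to \cite{BNS}.

By \eqref{e:L1} we may assume that $m$ is large. Put
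\[
\kappa:=m^{-1/2400},\qquad\vartheta:=(\kappa/m)^{1/3},\qquad w:=\frac1m\sum_{p\in\cP}\varepsilon_pc_p.
\]
We must show that $\|w\one_{|n|>N_0}\|_*\lesssim\kappa$.

\emph{Step 1: weights from biased cubes.}
Let $\Omega_i:=\{0,1\}^{\cP}$, where the coordinates $\omega_{i,p}$ are independent and equal $1$ with probability $\vartheta$. Let $d(\omega)$ be the product of those $p$ with $\omega_{0,p}=\omega_{1,p}=\omega_{2,p}=1$. To a real function $U$ on $\Omega_0\times\Omega_1\times\Omega_2$ we associate the $P$-periodic weight
\[
w[U](n):=\EE_\omega U(\omega)\,d(\omega)\one_{d(\omega)\mid n}=\EE_\omega U(\omega)\prod_{p\in\cP}\big(1+\omega_{0,p}\omega_{1,p}\omega_{2,p}\,c_p(n)\big).
\]
By \eqref{e:L1},
\begin{equation}\label{e:cube1}
\|w[U]\one_{|n|>N_0}\|_*\lesssim\|U\|_{L^1}.
\end{equation}

Next choose independent uniform elements $u_{i,p}\in\Z/p$, and define
\[
y_i(\omega_i):=\big((1-\omega_{i,p})u_{i,p}\big)_{p\in\cP}\in\prod_{p\in\cP}\Z/p=\Z/P.
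\]
For fixed $\omega$, the sum $\sum_iy_i(\omega_i)$ is uniformly distributed on the multiples of $d(\omega)$. So $w[U]$ is the average over $u$ of weights of the form in Lemma~\ref{l:periodic}. Since $N_0\ge10P^2\ge10Pm^{1/8}$, that lemma gives
\begin{equation}\label{e:cube2}
\|w[U]\one_{|n|>N_0}\|_*\lesssim m^{-1/800}\qquad\text{if }|U|\le1\text{ and }\|U\|_\Box\le m^{-1/8}.
\end{equation}

\emph{Step 2: the choice of weight.}
Put
\[
\beta_{i,p}:=\frac{\omega_{i,p}-\vartheta}{\vartheta(1-\vartheta)},\qquad W:=\frac1m\sum_{p\in\cP}\varepsilon_p\,\beta_{0,p}\beta_{1,p}\beta_{2,p}.
\]
We have $\EE\beta_{i,p}=0$, $\EE\beta_{i,p}\omega_{i,p}=1$, and $\EE|\beta_{i,p}|^l\lesssim_l\vartheta^{1-l}$ for $l\ge1$. By independence,
\[
w[W]=\frac1m\sum_{p\in\cP}\varepsilon_pc_p\prod_{p'\in\cP\setminus\{p\}}(1+\vartheta^3c_{p'}).
\]
On $\Z/P$ the functions $c_p$ are independent, and $\EE|c_p|\le2$. Therefore
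\begin{equation}\label{e:approx}
\EE_{n\in\Z/P}\big|w[W](n)-w(n)\big|\le2\big((1+2\vartheta^3)^m-1\big)\lesssim\kappa.
\end{equation}

\emph{Step 3: moments and box norm.}
The function $W$ is a sum of $m$ independent terms of mean zero, each with $l$th absolute moment $O_l(\kappa^{1-l}/m)$. In the expansion of $\EE W^l$, a given pattern of $j$ distinct primes contributes $O_l(\kappa^{j-l})$. Hence
\begin{equation}\label{e:moments}
\|W\|_{L^l}\lesssim_l\kappa^{-1}\qquad\text{for every even }l.
\end{equation}

Expanding $\|W\|_\Box^8$ gives a sum over labellings of $\{0,1\}^3$ by primes of $\cP$. Each expectation factors over the six faces of the cube. It vanishes if some label occurs exactly once on some face.

In a surviving labelling, any label that is used occurs at two distinct vertices. These lie on a pair of opposite faces, so the label occurs at least four times. Thus there are two cases.
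\begin{itemize}
\item One label is used. There are $m$ such labellings, and each face contributes $O(\vartheta^{-3})$.
\item Two labels are used, four times each. There are $O(m^2)$ such labellings. At most two faces carry a single label, and every other face contributes $O(\vartheta^{-2})$.
\end{itemize}
It follows that
\begin{equation}\label{e:boxW}
\|W\|_\Box^8\lesssim m^{-7}\vartheta^{-18}+m^{-6}\vartheta^{-14}\lesssim m^{-1}\kappa^{-8}.
\end{equation}

\emph{Step 4: truncation.}
Let $W':=W\one_{|W|\le\kappa^{-2}}$ and $W'':=W-W'$. By \eqref{e:moments}, for even $l$,
\[
\EE|W''|^8\le\kappa^{2l}\,\EE|W|^{l+8}\lesssim_l\kappa^{l-8}.
\]
A sufficiently large absolute $l$ gives $\|W''\|_\Box\le\|W''\|_{L^8}\lesssim1/m$. With \eqref{e:boxW}, this yields $\|\kappa^2W'\|_\Box\lesssim\kappa m^{-1/8}$. So \eqref{e:cube2} applies to $U=\kappa^2W'$ once $m$ is large.

Finally write $w=w[W']+w[W'']+(w-w[W])$. By \eqref{e:cube2}, \eqref{e:cube1}, and \eqref{e:approx} together with \eqref{e:L1},
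\[
\|w\one_{|n|>N_0}\|_*\lesssim\kappa^{-2}m^{-1/800}+m^{-1}+\kappa\lesssim\kappa.\qquad\qed
\]

\section{The Energy Argument}\label{s:heat}

This section proves Theorem~\ref{t:box}. The cubic matrix energy, the trace inequality, the heat flows, and the entrywise treatment of variable truncations are due to \cite{OAmax,OAvar}. That work builds in turn on the telescoping arguments of Kova\v c \cite{Kovac} and Durcik \cite{Durcik}. We need a version which carries the auxiliary spaces, allows shifted kernels, and retains the Schatten norm of one edge, so we give complete proofs. All functions and matrices in this section are real, which is no loss of generality.

\subsection{Matrix Inequalities}
For a matrix $R$, write $|R|:=(R^TR)^{1/2}$ and
\[
E(R):=\tfrac23\tr|R|^3=E(R^T).
\]
Let $h$ be a symmetric matrix indexed by the rows of $R$. In an orthonormal eigenbasis of $RR^T$, with eigenvalues $\sigma_a^2$ and $\sigma_a\ge0$, define
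\[
\cD(R,h):=\sum_{a,b}\frac{\sigma_a^2\sigma_b^2}{\sigma_a+\sigma_b}h_{ab}^2,
\]
where $0/0:=0$. This is a nonnegative quadratic form in $h$, and we write $\cD(R;h,h')$ for the associated bilinear form. The coefficient is at most $\sigma_a^3+\sigma_b^3$, so $\cD(R,h)\lesssim\|h\|_{\rm op}^2E(R)$.

By the singular value decomposition, $\cD(R,h)=\sum Y_{ab}^2/(\sigma_a+\sigma_b)$, where $Y=R^ThR$ is written in an eigenbasis of $|R|$. Completing the square gives
\begin{equation}\label{e:var}
\cD(R,h)=\sup_{Z=Z^T}\big\{2\tr(R^ThRZ)-2\tr(|R|Z^2)\big\}.
\end{equation}
On the range of $R^T$, the derivative of $(R^TR+tY)^{1/2}$ at $t=0$ has entries $Y_{ab}/(\sigma_a+\sigma_b)$. Hence
\begin{equation}\label{e:hess}
\frac{d^2}{dt^2}\Big|_{t=0}\tfrac23\tr\big(R^T(1+th)R\big)^{3/2}=\cD(R,h).
\end{equation}

\begin{lemma}\label{l:mono}
Let $K>0$.
\begin{enumerate}
\item[(a)] If $\tilde R^T\tilde h\tilde R=R^ThR$ and $R^TR\le K\tilde R^T\tilde R$, then $\cD(\tilde R,\tilde h)\le K^{1/2}\cD(R,h)$.
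\item[(b)] If $\tilde R\tilde R^T\le KRR^T$, then $\cD(\tilde R,h)\le K^{3/2}\cD(R,h)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from \eqref{e:var}, because the square root is operator monotone. For (b), suppose that $A=RR^T$ is invertible. Then
\[
\cD(R,h)=\big\langle h,(A^{-1}\otimes A^{-1/2}+A^{-1/2}\otimes A^{-1})^{-1}h\big\rangle.
\]
Both $A^{-1}$ and $A^{-1/2}$ decrease as $A$ increases. So this expression increases with $A$, and it is homogeneous of degree $3/2$. In general, add a small multiple of the identity and pass to the limit.
\end{proof}

The next lemma is the mixed trace inequality of \cite{OAmax,OAvar}.

\begin{lemma}\label{l:trace}
Let $A=(A_{ij})_{0\le i,j\le2}$ be a symmetric block matrix with zero diagonal blocks, and let $R_i$ be its $i$th block row. For symmetric matrices $h_i$ of the appropriate sizes,
\[
|\tr(h_0A_{01}h_1A_{12}h_2A_{20})|\lesssim\max_i\|h_i\|_{\rm op}\sum_i\cD(R_i,h_i).
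\]
\end{lemma}

\begin{proof}
Extend each $h_i$ by zero to the other blocks. Since $Ah_iA=R_i^Th_iR_i$ and $R_i^TR_i\le A^2$, Lemma~\ref{l:mono}(a) gives $\cD(A,h_i)\le\cD(R_i,h_i)$. Diagonalize $A$, ordering its eigenvalues so that $|\lambda_1|\le|\lambda_2|\le\cdots$. The trace equals
\[
\tr(h_0Ah_1Ah_2A)=\sum_{a,b,c}(h_0)_{ca}\lambda_a(h_1)_{ab}\lambda_b(h_2)_{bc}\lambda_c.
\]
Split the sum into the regions $\{a,b\le c\}$, $\{b\le a,\ c<a\}$ and $\{a,c<b\}$. The first contributes at most
\[
\|h_1\|_{\rm op}\sum_c|\lambda_c|\Big(\sum_{a\le c}\lambda_a^2(h_0)_{ca}^2\Big)^{1/2}\Big(\sum_{b\le c}\lambda_b^2(h_2)_{bc}^2\Big)^{1/2}.
\]
For $a\le c$ we have $|\lambda_c|\lambda_a^2\le2\lambda_a^2\lambda_c^2/(|\lambda_a|+|\lambda_c|)$. So this is at most $\|h_1\|_{\rm op}(\cD(A,h_0)+\cD(A,h_2))$. The other two regions are treated in the same way.
\end{proof}

\subsection{The Heat Flow}
Let $\gamma_v(t):=(2\pi v)^{-1/2}e^{-t^2/2v}$. We will use the bound
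\begin{equation}\label{e:shift}
\gamma_v(t+\theta)\lesssim\gamma_{2v}(t)\qquad(v\ge1,\ |\theta|\le3).
\end{equation}

Fix $1\le s_0<s_1$. Let $F\ge0$, $G$ and $H$ be finitely supported functions on $X_0\times X_1$, $X_1\times X_2$ and $X_2\times X_0$. For $s_0\le s\le s_1$, let $F_s$ be a function on $X_0\times X_1$ which is $C^1$ in $s$ and satisfies
\begin{equation}\label{e:Fs}
|F_s|\le F,\qquad\int_{s_0}^{s_1}|\partial_sF_s|\,ds\le F.
\end{equation}
Write $G_{x_1,x_2}$ for the restriction of $G$ to the copy of $\Omega_1\times\Omega_2$ over $(x_1,x_2)$, and put
\[
[G]^3:=\sum_{x_1,x_2}\|G_{x_1,x_2}\|_{\cS^3}^3,\qquad\mathcal N:=\|F\|_3^3+\|H\|_3^3+[G]^3+\|F\|_3^2\|G\|_3.
\]
We use the notation $[\,\cdot\,]$ on the other two edges as well. Note that $[G]\le\|G\|_3$.

To form matrices, restrict each $X_i$ to a finite set $\{|x_i|\le x_{\max}\}$ large enough to carry the three functions. Let $\Phi_{01}=F_s$, $\Phi_{12}=G$, $\Phi_{20}=H$, and $\Phi_{ji}(z',z)=\Phi_{ij}(z,z')$. Given positive functions $m_i$ on $X_i$, which we call masses, put
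\[
A_{ij}(z,z'):=m_i(z)^{1/2}\Phi_{ij}(z,z')m_j(z')^{1/2}.
\]
For $\{i,j,k\}=\{0,1,2\}$, the \emph{star at $i$} is the matrix $(A_{ij}\ A_{ik})$. Let $\Pi:=\{\zeta\in\R^3:\zeta_0+\zeta_1+\zeta_2=0\}$, with Lebesgue measure $d\zeta$ in any two of the coordinates.

\begin{lemma}\label{l:flow}
Let $\{i,j,k\}=\{0,1,2\}$ and $L\ge1$, and put $\alpha_i=1$, $\alpha_j=\alpha_k=L$. For $l=0,1,2$ define
\[
m_l(z):=\gamma_{\alpha_ls}(\xi_l(z)-\zeta_l)\,\nu_l(\{z\}),\qquad h_l:=\operatorname{diag}\Big(\frac{\xi_l(z)-\zeta_l}{\alpha_ls}\Big).
\]
Let $R$ be the star at $i$ for these masses. Then, uniformly in $L$,
\[
\int_{s_0}^{s_1}\int_\Pi\cD(R,h_i)\,d\zeta\,ds\lesssim\mathcal N.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: the energy identity.}
For fixed $\Phi$, the rank of $R$ does not depend on the masses. So $E(R)$ is a smooth function of the masses. As a function of the matrix $R$, the energy is $C^1$, with gradient $2R|R|$. The contribution of $\partial_sF_s$ to $\partial_sE(R)$ is therefore
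\[
\Sigma_R:=2\langle R|R|,\dot R\rangle,
\]
where $\dot R$ is the star formed with $(\partial_sF_s,0,0)$ in place of $(F_s,G,H)$.

Write $\partial_l:=\partial/\partial\zeta_l$. Then $\partial_lm_l=h_lm_l$ and $2\partial_sm_l=\alpha_l\partial_l^2m_l$. Extend $h_j$ and $h_k$ by zero to all the columns of $R$. Applying \eqref{e:hess} to $R$ and to $R^T$, the chain rule gives
\begin{align*}
2\partial_sE(R)&=2\Sigma_R+\sum_l\alpha_l\partial_l^2E(R)-\cD(R,h_i)-L\cD(R^T,h_j)-L\cD(R^T,h_k),\\
\partial_j\partial_kE(R)&=\cD(R^T;h_j,h_k).
\end{align*}
All these terms, and the first derivatives $\partial_lE(R)$, have Gaussian decay on $\Pi$, uniformly in $s\in[s_0,s_1]$.

The fields $\partial_l-\partial_{l'}$ are tangent to $\Pi$. Since
\[
\partial_l^2-\partial_j^2=(\partial_l-\partial_j)(\partial_l+\partial_j),\qquad\partial_j^2-\partial_j\partial_k=(\partial_j-\partial_k)\partial_j,
\]
each $\partial_l^2E(R)$ has the same integral over $\Pi$ as $\partial_j\partial_kE(R)$. Setting $\Delta_R(s):=\int_\Pi(\Sigma_R-\partial_sE(R))\,d\zeta$, we obtain
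\begin{equation}\label{e:identity}
2\Delta_R=\int_\Pi\Big(\cD(R,h_i)+L\cD(R^T,h_j)+L\cD(R^T,h_k)-(1+2L)\cD(R^T;h_j,h_k)\Big)d\zeta.
\end{equation}
By Cauchy--Schwarz,
\[
\int_\Pi\cD(R,h_i)\,d\zeta\le2\Delta_R+\frac12\int_\Pi\big(\cD(R^T,h_j)+\cD(R^T,h_k)\big)\,d\zeta.
\]

Identity \eqref{e:identity} also holds for $R':=(A_{ij}\ 0)$ and $R'':=(0\ A_{ik})$, and for these the mixed term vanishes. Moreover $\cD(R^T,h_j)\le\cD(R'^T,h_j)$ by Lemma~\ref{l:mono}(a). Hence $\int_\Pi\cD(R^T,h_j)\,d\zeta\le2\Delta_{R'}$, and similarly for $h_k$ and $R''$. We conclude that
\[
\int_\Pi\cD(R,h_i)\,d\zeta\le2\Delta_R+\Delta_{R'}+\Delta_{R''}.
\]
Since $E\ge0$, it now suffices to prove
\begin{equation}\label{e:two}
\int_\Pi E(R)\big|_{s=s_0}\,d\zeta\lesssim\mathcal N,\qquad\int_{s_0}^{s_1}\int_\Pi|\Sigma_R|\,d\zeta\,ds\lesssim\mathcal N.
\end{equation}
The same bounds for $R'$ and $R''$ follow by setting one function equal to zero.

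\emph{Step 2: the initial energy.}
The triangle inequality in $\cS^{3/2}$ gives
\[
\|(B_1\ B_2\ \cdots)\|_{\cS^3}^2=\Big\|\sum_lB_lB_l^T\Big\|_{\cS^{3/2}}\le\sum_l\|B_l\|_{\cS^3}^2.
\]
Applying this to rows and then to columns, we get the same inequality for any block matrix. With \eqref{e:shift}, at $s=s_0$,
\[
\|A_{ij}\|_{\cS^3}^2\lesssim\sum_{x,x'}\gamma_{2\alpha_is_0}(x-\zeta_i)\gamma_{2\alpha_js_0}(x'-\zeta_j)\|(\Phi_{ij})_{x,x'}\|_{\cS^3}^2.
\]
The Gaussian factors have sum $O(1)$ because $s_0\ge1$. By H\"older's inequality, the same estimate holds with cubes in place of squares. Integrating in $(\zeta_i,\zeta_j)$ gives $\int_\Pi\|A_{ij}\|_{\cS^3}^3\,d\zeta\lesssim[\Phi_{ij}]^3\le\mathcal N$. The same holds for $A_{ik}$, which proves the first bound in \eqref{e:two}.

\emph{Step 3: the variation of $F_s$.}
If $i=2$, then $\Sigma_R=0$. Suppose that $i=1$. Each entry of $R|R|$ is bounded by the product of the Euclidean norms of the corresponding row and column of $R$. Hence
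\[
|\Sigma_R|\le2\sum_{z_0,z_1}|\partial_sF_s(z_0,z_1)|\,m_0(z_0)m_1(z_1)\,(U_0+U_2)^{1/2}U_1^{1/2},
\]
where
\[
U_0:=\sum_zF(z,z_1)^2m_0(z),\qquad U_1:=\sum_zF(z_0,z)^2m_1(z),\qquad U_2:=\sum_zG(z_1,z)^2m_2(z).
\]
For fixed $z_0,z_1$, consider the probability measure $\gamma_{\alpha_0s}(\xi_0(z_0)-\zeta_0)\gamma_{\alpha_1s}(\xi_1(z_1)-\zeta_1)\,d\zeta$ on $\Pi$. Under it, the Gaussian factors of $m_0(z)$, $m_1(z)$ and $m_2(z)$ have means
\[
\gamma_{2\alpha_0s}(\xi_0(z)-\xi_0(z_0)),\quad\gamma_{2\alpha_1s}(\xi_1(z)-\xi_1(z_1)),\quad\gamma_{(1+2L)s}(\xi_2(z)+\xi_0(z_0)+\xi_1(z_1)).
\]
By \eqref{e:shift}, the mean of $U_l$ is therefore $O(\mathsf u_l(z_0,z_1)^2)$, uniformly in $s$ and $L$, where
\begin{gather*}
\mathsf u_0^2:=\MM\big[\EE_\omega F((\cdot,\omega),z_1)^2\big](x_0),\qquad\mathsf u_1^2:=\MM\big[\EE_\omega F(z_0,(\cdot,\omega))^2\big](x_1),\\
\mathsf u_2^2:=\MM\big[\EE_\omega G(z_1,(\cdot,\omega))^2\big](-x_0-x_1).
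\end{gather*}
The maximal theorem on $\ell^{3/2}$ and Jensen's inequality give $\|\mathsf u_0\|_3+\|\mathsf u_1\|_3\lesssim\|F\|_3$ and $\|\mathsf u_2\|_3\lesssim\|G\|_3$. Now Cauchy--Schwarz in $\zeta$ and \eqref{e:Fs} yield
\[
\int_{s_0}^{s_1}\int_\Pi|\Sigma_R|\,d\zeta\,ds\lesssim\iint F\,(\mathsf u_0+\mathsf u_2)\,\mathsf u_1\,d\nu_0\,d\nu_1\lesssim\|F\|_3^2\big(\|F\|_3+\|G\|_3\big).
\]
For $i=0$ the same argument gives $\|F\|_3^2(\|F\|_3+\|H\|_3)$. Both quantities are $O(\mathcal N)$.
\end{proof}

Put $\psi_s:=s^{3/2}\gamma_{3s}'''$.

\begin{proposition}\label{p:smooth}
For every $u\in\R$,
\[
\int_{s_0}^{s_1}\Big|\iiint F_sGH\,\psi_s(\xi-u\sqrt s)\,d\nu_0\,d\nu_1\,d\nu_2\Big|\,\frac{ds}s\lesssim(1+|u|)^{3/2}\mathcal N.
\]
\end{proposition}

\begin{proof}
Since $\gamma_{3s}'''=\gamma_s'*\gamma_s'*\gamma_s'$,
\[
\psi_s(\xi-u\sqrt s)=\int_{\tilde\zeta_0+\tilde\zeta_1+\tilde\zeta_2=u\sqrt s}\ \prod_l\sqrt s\,\gamma_s'(\xi_l-\tilde\zeta_l)\,d\tilde\zeta.
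\]
Fix $\tilde\zeta$. Use the masses and diagonal matrices
\[
\tilde m_l(z):=\gamma_{2s}(\xi_l(z)-\tilde\zeta_l)\,\nu_l(\{z\}),\qquad\tilde h_l:=\operatorname{diag}\Big(\frac{\sqrt s\,\gamma_s'}{\gamma_{2s}}(\xi_l(z)-\tilde\zeta_l)\Big),
\]
and let $\tilde R_i$ be the corresponding stars. We have $\|\tilde h_l\|_{\rm op}\lesssim1$. The integral of $F_sGH\prod_l\sqrt s\,\gamma_s'(\xi_l-\tilde\zeta_l)$ is the trace in Lemma~\ref{l:trace}, so it is $O(\sum_i\cD(\tilde R_i,\tilde h_i))$.

Fix $i$ and choose $j\ne i$. Obtain $\zeta\in\Pi$ from $\tilde\zeta$ by subtracting $u\sqrt s$ from the $j$th coordinate. Let $m_l,h_l,R$ be as in Lemma~\ref{l:flow}, with $L=4(1+u^2)$. Let $\hat R$ be the star at $i$ with row masses $\tilde m_i$ and column masses $m_j,m_k$.

For $|v|\le|u|\sqrt s$ we have $(t+v)^2/(2Ls)\le t^2/(4s)+1/4$, so $\gamma_{2s}(t)\lesssim L^{1/2}\gamma_{Ls}(t+v)$. Therefore $\tilde R_i\tilde R_i^T\le CL^{1/2}\hat R\hat R^T$. Next, $\tilde h_i\tilde m_i=-\sqrt s\,h_im_i$ and $m_i\le\sqrt2\,\tilde m_i$. Therefore
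\[
\hat R^T\tilde h_i\hat R=-\sqrt s\,R^Th_iR,\qquad R^TR\le\sqrt2\,\hat R^T\hat R.
\]
The two parts of Lemma~\ref{l:mono} give
\[
\cD(\tilde R_i,\tilde h_i)\lesssim L^{3/4}\cD(\hat R,\tilde h_i)\lesssim L^{3/4}s\,\cD(R,h_i).
\]
Integrate against $d\zeta\,ds/s$ and apply Lemma~\ref{l:flow}.
\end{proof}

\subsection{Absorbing the Weight}
The gain in Theorem~\ref{t:box} comes from the next lemma.

\begin{lemma}\label{l:absorb}
Let $W$ and $\delta$ be as in Theorem~\ref{t:box}. Every real function $\Gamma$ on $\Omega_1\times\Omega_2$ satisfies
\[
\EE_{\omega_0}\|W(\omega_0,\cdot,\cdot)\Gamma\|_{\cS^3}^3\lesssim\delta^{3/2}\,\EE|\Gamma|^3,
\]
where the product is taken pointwise.
\end{lemma}

\begin{proof}
Normalize $\EE|\Gamma|^3=1$. The part of $\Gamma$ where $|\Gamma|>1/\delta$ has $L^2$ norm at most $\delta^{1/2}$, so its contribution is acceptable. Let $\Gamma'$ be the remaining part, so that $\EE\Gamma'^4\le1/\delta$. With products over the four pairs in $\{\omega_1,\omega_1'\}\times\{\omega_2,\omega_2'\}$, Cauchy--Schwarz gives
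\[
\EE_{\omega_0}\|W\Gamma'\|_{\cS^4}^4=\EE\Big(\prod\Gamma'\cdot\EE_{\omega_0}\prod W\Big)\le\|\Gamma'^2\|_{\cS^4}^2\|W\|_\Box^4\le\delta^4\,\EE\Gamma'^4\le\delta^3.
\]
To finish, use $\|W\Gamma'\|_{\cS^3}^3\le\|W\Gamma'\|_{\cS^2}\|W\Gamma'\|_{\cS^4}^2$ and $\|W\Gamma'\|_{\cS^2}\le1$.
\end{proof}

Fix $\omega_0$. Apply Proposition~\ref{p:smooth} with $\Omega_0$ replaced by the one-point space $\{\omega_0\}$, and with $G$ replaced by $W(\omega_0,\cdot,\cdot)G$. Then average over $\omega_0$, using Lemma~\ref{l:absorb} for each $G_{x_1,x_2}$. The average of $\mathcal N$ is
\[
\lesssim\|F\|_3^3+\|H\|_3^3+\delta^{3/2}\|G\|_3^3+\|F\|_3^2\|G\|_3.
\]
This is $O(1)$ when $\|F\|_3=\delta^{1/4}$, $\|G\|_3=\delta^{-1/2}$ and $\|H\|_3=1$. By homogeneity in each of the three functions,
\begin{equation}\label{e:gain}
\Big|\int_{s_0}^{s_1}\iiint WF_sGH\,\psi_s(\xi-u\sqrt s)\,d\nu_0\,d\nu_1\,d\nu_2\,\frac{ds}s\Big|\lesssim(1+|u|)^{3/2}\delta^{1/4}\|F\|_3\|G\|_3\|H\|_3.
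\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:box}]
Normalize $\|G\|_3=\|H\|_3=1$. Put $\epsilon:=\delta^{1/20}/10$, so that $\epsilon N_0\ge1$. For a kernel $K$ on $\R$, let $B[K]:=\int K(\xi)WGH\,d\nu_2$. Define
\[
\eta_0:=2\cdot\one_{[-1,1]}-\one_{[-2,2]},\qquad\eta:=\eta_0*\gamma_{3\epsilon^2},
\]
and
\[
K_N^0(t):=\frac{\eta_0(t/N)-\eta_0(t/N_0)}t,\qquad K_N(t):=\frac{\eta(t/N)-\eta(t/N_0)}t,
\]
with value zero at $t=0$.

We have $B[K_N^0]=2B_N-B_{2N}+B_{2N_0}$. Let $\operatorname{osc}$ denote the oscillation over $N\ge N_0$, which is finite at each point. Then $2\operatorname{osc}B_N\le\operatorname{osc}B[K_N^0]+\operatorname{osc}B_N$. Since $B_{N_0}=0$,
\begin{equation}\label{e:osc}
\sup_N|B_N|\le2\sup_N|B[K_N^0]|.
\end{equation}

\emph{The smooth kernel.}
The function $\eta_0$ is even and has integral zero. So $\eta_0=-a''$ for a bounded function $a$ supported in $[-2,2]$, and $-\eta'=a*\gamma'''_{3\epsilon^2}$. Substituting $s=\epsilon^2\lambda^2$, we find
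\[
K_N(t)=-\int_{N_0}^N\eta'(t/\lambda)\,\frac{d\lambda}{\lambda^2}=\frac1{2\epsilon^3}\int_{-2}^2a(v)\int_{\epsilon^2N_0^2}^{\epsilon^2N^2}\psi_s\Big(t-\frac v\epsilon\sqrt s\Big)\frac{ds}s\,dv.
\]
Let $N=N(z_0,z_1)\ge N_0$ be arbitrary, and test $B[K_N]$ against a finitely supported $F^\circ\in L^3(X_0\times X_1)$. For each $v$ we obtain the form in \eqref{e:gain}, with $s_0=\epsilon^2N_0^2$, $u=v/\epsilon$ and $F_s=F^\circ\one_{s\le\epsilon^2N^2}$. Approximate the indicator by smooth decreasing functions of $s$ with values in $[0,1]$. Then \eqref{e:Fs} holds with $F=|F^\circ|$, and dominated convergence gives
\begin{equation}\label{e:smoothmax}
\big\|\sup_N|B[K_N]|\big\|_{3/2}\lesssim\epsilon^{-9/2}\delta^{1/4}\lesssim\delta^{1/40}.
\end{equation}

\emph{The error.}
We have $\eta(0)\ge1/2$ and $|\eta(0)-1|\lesssim\epsilon^{10}$. Put $\chi(t):=(\eta_0(t)-\eta(t)/\eta(0))/t$ and $\chi(0):=0$. Then
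\[
K_N^0(t)-\frac{K_N(t)}{\eta(0)}=\frac{\chi(t/N)}N-\frac{\chi(t/N_0)}{N_0},\qquad|\chi(t)|\lesssim\sum_{b\in\{\pm1,\pm2\}}\Big(1+\frac{|t-b|}\epsilon\Big)^{-10}.
\]
For $|t|\ge1/2$ the last bound follows from Gaussian decay. For $|t|\le1/2$ it holds because the numerator of $\chi$ vanishes at $0$ and has derivative $O(\epsilon^{10})$. Consequently
\[
\frac{|\chi(\xi/N)|}N\lesssim\sum_b\sum_{j\ge0}\frac{2^{-10j}}N\one_{|\xi-bN|\le2^j\epsilon N}.
\]
Fix $z_0,z_1,\omega_2$ and $N\ge N_0$. Since $\epsilon N\ge1$, the $j$th indicator selects $O(2^j\epsilon N)$ values of $x_2$, all within $O(2^jN)$ of $-x_0-x_1$. H\"older's inequality with exponents $(5,\frac52,\frac52)$ shows that $\sup_N|B[K_N^0-K_N/\eta(0)]|$ is at most a constant times
\[
\epsilon^{1/5}\,\EE_{\omega_2}\Big(\MM\big[|G(z_1,(\cdot,\omega_2))|^{5/2}\big]\cdot\MM\big[|H((\cdot,\omega_2),z_0)|^{5/2}\big]\Big)^{2/5}(-x_0-x_1).
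\]
By H\"older's inequality and the maximal theorem on $\ell^{6/5}$, this has $L^{3/2}$ norm $O(\epsilon^{1/5})=O(\delta^{1/100})$. Together with \eqref{e:osc} and \eqref{e:smoothmax}, this proves the theorem.
\end{proof}

\section{Proof of Theorem~\ref{t:main}}\label{s:final}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $\|\cdot\|$ be $\|\cdot\|_{p_1,p_2}$ with $r>1$ for part (i), and $\|\cdot\|_{p_1,p_2;\rho}$ for part (ii), where we may assume $\rho<\infty$. We must show that $\|\Lambda\|<\infty$. By \eqref{e:decomp}, \eqref{e:error} and \eqref{e:trivial}, it suffices to show that $\sum_Q\|w_Q\|<\infty$.

Lemma~\ref{l:integers} and \eqref{e:divsum} give $\|w_Q\|\lesssim\log^22Q$ throughout each of the two ranges. Both ranges are open. So the given tuple of reciprocal exponents is a proper convex combination of $(\frac13,\frac13)$, respectively $(\frac13,\frac13,0)$, and another tuple in the same range. By Lemma~\ref{l:norms}(c) and Proposition~\ref{p:decay},
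\[
\|w_Q\|\lesssim(\log^22Q)\exp(-c\sqrt{\log Q}).
\]
This is summable over dyadic $Q$.

It remains to show that $r>1$ is necessary. Let $f=g$ be the indicator of $\{(x,-x):|x|\le N\}$. For $|x|,|y|\le N$ with $x+y\ne0$, we have $|\cT_{2N}(f,g)(x,y)|=\Lambda(x+y)/|x+y|$. If $r\le1$, then
\[
\|\cT_{2N}(f,g)\|_{\ell^r}^r\ge N\sum_{1\le n\le N}\frac{\Lambda(n)}n\gtrsim N\log N,
\]
whereas $(\|f\|_{\ell^{p_1}}\|g\|_{\ell^{p_2}})^r=2N+1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:ergodic}]
Apply Calder\'on's transference principle \cite{Calderon} to the $\Z^2$-action $T^aS^b$. Both estimates of Theorem~\ref{t:main} then hold on $X$ for the sums
\[
\sum_{1\le|n|\le N}\frac{\Lambda(n)}nf(T^nx)g(S^nx).
\]
If $p_1,p_2>2$, these sums have finite $\rho$-variation almost everywhere for some $\rho<\infty$. So they converge almost everywhere, and in $L^r$ by dominated convergence. For general admissible exponents, the case $(2r,2r)$ gives $L^r$ convergence when $f,g$ are bounded with support of finite measure. The uniform bound in part (i) extends this to all $f,g$.

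Terms with absolutely summable coefficients converge absolutely, both in $L^r$ and almost everywhere. This removes the higher prime powers. Finally, if $p$ is the $j$th prime, the prime number theorem gives
\[
\frac1j=\frac{\log p}p\Big(1+\frac1{\log p}\Big)^{-1}+O\Big(\frac1{j\log^22j}\Big).
\]
The error is summable, and the factor $(1+1/\log p)^{-1}$ is bounded and monotone. Abel's test gives the last assertion.
\end{proof}

We close by recovering the two operators from the introduction. For $\mathcal H_{\mathbb P}$, use the transferred estimates with $X=\Z$, $Tx=x-1$ and $Sx=x+1$. For $\mathcal C_{\mathbb P}$ we adapt the substitution in \cite[Appendix B]{KTZ}. Given $\varphi$, $u$ and a real function $\theta$ on $\Z$, take
\[
f(x,y)=\varphi(x)\one_{|y|\le2N},\qquad g(x,y)=u(x)e^{-2\pi i\theta(x)y}\one_{|y|\le2N}.
\]
For $|y|\le N$,
\[
|\cT_N(f,g)(x,y)|=|u(x)|\,\Big|\sum_{1\le|n|\le N}\frac{\Lambda(n)}n\varphi(x-n)e^{2\pi in\theta(x)}\Big|.
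\]
Given $1<p_1<\infty$, choose $p_2$ so that $(p_1,p_2)$ is admissible, and apply Theorem~\ref{t:main}(i). Take the supremum over $u$ in the unit ball of $\ell^{p_2}$ and over $\theta$, and let $N\to\infty$. This gives $\|\mathcal C_{\mathbb P}\varphi\|_{\ell^{p_1}}\lesssim\|\varphi\|_{\ell^{p_1}}$.

\begin{thebibliography}{99}

\bibitem{BNS} L. Babai, N. Nisan, M. Szegedy, \emph{Multiparty protocols, pseudorandom generators for logspace, and time-space trade-offs}, J. Comput. System Sci. \textbf{45} (1992).

\bibitem{Calderon} A. P. Calder\'on, \emph{Ergodic theory and translation-invariant operators}, Proc. Nat. Acad. Sci. U.S.A. \textbf{59} (1968).

\bibitem{Demeter} C. Demeter, \emph{Pointwise convergence of the ergodic bilinear Hilbert transform}, Illinois J. Math. \textbf{51} (2007).

\bibitem{DT} C. Demeter, C. Thiele, \emph{On the two-dimensional bilinear Hilbert transform}, Amer. J. Math. \textbf{132} (2010).

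\bibitem{DPLMV} F. Di Plinio, K. Li, H. Martikainen, E. Vuorinen, \emph{Banach-valued multilinear singular integrals with modulation invariance}, Int. Math. Res. Not. (2022).

\bibitem{Durcik} P. Durcik, \emph{An $L^4$ estimate for a singular entangled quadrilinear form}, Math. Res. Lett. \textbf{22} (2015).

\bibitem{DKT} P. Durcik, V. Kova\v c, C. Thiele, \emph{Power-type cancellation for the simplex Hilbert transform}, J. Anal. Math. \textbf{139} (2019).

\bibitem{Elliott} P. D. T. A. Elliott, \emph{Probabilistic Number Theory I}, Springer, 1979.

\bibitem{F+} J. Fornal, A. Fragkos, B. Krause, M. Lacey, H. Mousavi, Y.-C. Sun, \emph{The Wiener Wintner theorem along the primes}, arXiv:2601.10459.

\bibitem{FK} J. Fornal, B. Krause, \emph{Double recurrence and almost sure convergence: primes and weighted theory}, arXiv:2603.22203.

\bibitem{FKLMS} A. Fragkos, B. Krause, M. Lacey, N. Miheisi, Y.-C. Sun, \emph{The bilinear Hilbert transform along the primes}, arXiv:2611.19335.

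\bibitem{FKMS} A. Fragkos, B. Krause, N. Miheisi, Y.-C. Sun, \emph{A variation norm Carleson theorem along the primes}, arXiv:2607.05560.

\bibitem{Kovac} V. Kova\v c, \emph{Boundedness of the twisted paraproduct}, Rev. Mat. Iberoam. \textbf{28} (2012).

\bibitem{KTZ} V. Kova\v c, C. Thiele, P. Zorin-Kranich, \emph{Dyadic triangular Hilbert transform of two general functions and one not too general function}, Forum Math. Sigma \textbf{3} (2015).

\bibitem{Lacey} M. Lacey, \emph{The bilinear maximal functions map into $L^p$ for $2/3<p\le1$}, Ann. of Math. \textbf{151} (2000).

\bibitem{LT97} M. Lacey, C. Thiele, \emph{$L^p$ estimates on the bilinear Hilbert transform for $2<p<\infty$}, Ann. of Math. \textbf{146} (1997).

\bibitem{LT99} M. Lacey, C. Thiele, \emph{On Calder\'on's conjecture}, Ann. of Math. \textbf{149} (1999).

\bibitem{LLWW} W. Li, B. Liu, H. Wang, S. Wu, \emph{The triangular Hilbert transform: the full H\"older range and maximal truncations}, arXiv:2612.22040.

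\bibitem{MT} M. Mirek, B. Trojan, \emph{Cotlar's ergodic theorem along the prime numbers}, J. Fourier Anal. Appl. \textbf{21} (2015).

\bibitem{OAmax} OpenAI, \emph{The maximal triangular Hilbert transform at the symmetric point}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{OAvar} OpenAI, \emph{Annular variation of the triangular Hilbert transform at the symmetric point}, preprint, October 2026, \texttt{github.com/openai/math}.

\bibitem{ZK} P. Zorin-Kranich, \emph{Cancellation for the simplex Hilbert transform}, Math. Res. Lett. \textbf{24} (2017).

\end{thebibliography}
\end{document}
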